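\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\ar}{\mathrm{area}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Amin}{A_{\mathrm{min}}}
\renewcommand{\Re}{\mathrm{Re}\,}
\title{Equality in the area bound for Lagrangian submanifolds of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
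\begin{document}
\maketitle

\begin{abstract}
Cieliebak and Mohnke proved that a closed Lagrangian submanifold of $\CP^n$ which admits a metric of nonpositive curvature bounds a disk of positive area at most $\pi/(n+1)$. We show that the bound improves to $\pi/(n+2)$ unless the Lagrangian is a monotone torus, and that the new constant is optimal. In particular, every orientable monotone Lagrangian submanifold of nonpositive curvature in $\CP^n$ is a torus. The proof combines an index formula for a family of Floer complexes with the Hodge theory of the disk potential.
\end{abstract}

\section{Introduction}

All Lagrangian submanifolds in this paper are closed and connected. We say that $L$ has {\em nonpositive curvature} if it carries some Riemannian metric of nonpositive sectional curvature. It need not be orientable or spin.
\medskip

{\bf Complex projective space. }
Let $\om$ be the Fubini--Study form on $\CP^n$ for which a line has area $\pi$. Write $\Amin(L)$ for the infimum of the positive values of $\om$ on $\pi_2(\CP^n,L)$. Cieliebak and Mohnke~\cite[Theorems 1.1 and 1.2]{CM} showed that $\Amin(L)\leq\pi/(n+1)$ if $L$ has nonpositive curvature, and that for monotone $L$ their small disk has Maslov index $1$ or $2$. Monotone tori attain the bound. Our main result says that nothing else does.

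\begin{thm}\label{thm:main}
Let $L\subset\CP^n$ be a Lagrangian submanifold of nonpositive curvature which is not a monotone torus. Then $L$ bounds a smooth disk $u$ with
$$
   0<\int u^*\om\leq\frac{\pi}{n+2}.
$$
Hence $\Amin(L)=\pi/(n+1)$ holds for a Lagrangian submanifold of nonpositive curvature if and only if it is a monotone torus.
\end{thm}

\begin{thm}\label{thm:mon}
Let $L\subset\CP^n$ be a monotone Lagrangian submanifold of nonpositive curvature.

(a) If $L$ is not a torus, then it bounds a disk of Maslov index $1$ and area $\pi/(2n+2)$. In particular, if $L$ is orientable, then it is a torus.

(b) If $L$ is a torus, then $H_1(L;\Z)$ is generated by the boundaries of those classes of Maslov index $2$ in which the count of holomorphic disks through a point is nonzero.
\end{thm}

The constant in Theorem~\ref{thm:main} is optimal, as two examples show.

(1) The toric fibre whose basic disks have areas $\frac{\pi}{n+2}(1,\dots,1,2)$ has $\Amin=\pi/(n+2)$.

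(2) For every $n\geq3$ there is a Lagrangian $\Sigma\times T^{n-2}\subset\CP^n$ with $\Amin=\pi/(n+2)$, where $\Sigma$ is a surface of genus $5$; see Appendix~\ref{app:sharp}. So for $n\geq3$ the constant remains optimal if all tori are excluded.

Part (b) of Theorem~\ref{thm:mon} is related to Viterbo's question whether the $n+1$ disks constructed in~\cite{CM} generate $H_1(L)$. They need not, by~\cite[Appendix A]{CM}, but for monotone tori the disks of index $2$ taken together always do.

Minimal Lagrangian submanifolds of $\CP^n$ are monotone~\cite{CG}, so we also obtain

\begin{cor}
An embedded orientable minimal Lagrangian submanifold of $\CP^n$ which admits a metric of nonpositive curvature is a torus.
\end{cor}

{\bf Earlier work. }
Faisal and Li~\cite{FL} and Faisal~\cite{Fa2} extended the bound $\pi/(n+1)$ to oriented spin aspherical Lagrangians, and showed that those attaining it meet the Clifford torus. For tori, Theorem~\ref{thm:main} is Conjecture~1.8 of~\cite{CM}, which Faisal~\cite{Fa1} proved for $n=2$. Fukaya~\cite{Fu} and Damian~\cite{Da} observed that disks of Maslov index $2$ produce elements of $\pi_1(L)$ whose centralizers have finite index. El Alami~\cite{EA} showed that an oriented spin Lagrangian of nonpositive curvature which is graded and exact in the complement of $n+1$ generic hyperplanes is finitely covered by a torus. Tonkonog~\cite{To} identified the periods of the disk potential of a monotone torus with quantum periods. We do not use his theorem, but it explains why a hypergeometric local system appears below.

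The hardest case of Theorem~\ref{thm:main} is that of a flat manifold with nontrivial holonomy. We cannot treat it by assuming that some Floer cohomology of $L$ is nonzero, since this is unknown even for monotone tori (see~\cite{Fa2}).
\medskip

{\bf Outline of the proof. }
Suppose that $\Amin(L)\geq\pi/(n+1)$. In Sections~\ref{sec:strips} and~\ref{sec:index} we assemble the Floer complexes of $L$ with all toric fibres into a $K$-theory class and show that its index is $\pm1$. The class localizes at the Clifford torus, where it is an approximate matrix factorization of the difference of the two disk potentials. It therefore relates the level sets of these potentials. Comparing monodromies shows that $L$ is flat and monotone. The factorization then becomes an algebraic correspondence, which multiplies intersection forms by a number $d$. In Section~\ref{sec:hodge} we show that $1/d$ is an integer. In Section~\ref{sec:proofs} we show that $d/k$ is an integer for every prime $k$ dividing the order of the holonomy group. So this group is trivial.

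The Floer families follow Fukaya and Abouzaid~\cite{Ab}, and the passage to matrix factorizations follows Oh~\cite{Oh} and Cho, Hong and Lau~\cite{CHL}. Twisting by Poincar\'e and Bott classes is borrowed from Lusztig~\cite{Lu} and from Gromov and Lawson~\cite{GL}.

\begin{remark}
The curvature assumption is used through Lemma~\ref{lem:split}, and we do not prove the theorems for all aspherical manifolds. Unlike~\cite{CM}, we make no claim about the pointwise sign of $u^*\om$ in Theorem~\ref{thm:main}.
\end{remark}

\section{Holomorphic disks and strips}\label{sec:strips}

The theorems are elementary for $n=1$, so let $n\geq2$. We set $a:=\pi/(n+1)$. In this section and the next, $L$ has nonpositive curvature and satisfies
\begin{equation}\label{eq:hyp}
   \Amin(L)\geq a.
\end{equation}
We use the standard transversality, compactness, gluing and orientation theory for strips with domain dependent almost complex structures~\cite{Oh,Se,Ab}. No virtual techniques are needed.
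\medskip

{\bf Toric fibres. }
Let $\ell_i=\pi|z_i|^2/|z|^2$ for $i=0,\dots,n$, and let $\Phi=(\ell_1,\dots,\ell_n):\CP^n\to\Delta$ be the moment map. We view the $\ell_i$ as affine functions on the simplex $\Delta$. They all equal $a$ at the barycentre $c$. For an interior point $p$, the fibre $T_p=\Phi^{-1}(p)$ is a Lagrangian torus with angle coordinates $\theta\in\R^n/\Z^n$.

For the standard complex structure $J_0$, every nonconstant holomorphic disk on $T_p$ has Maslov index at least $2$. The disks of index $2$ are regular. Exactly $n+1$ of them pass through each point, with areas $\ell_i(p)$, and they have the same sign for the standard spin structure~\cite{Cho,CO}. Their boundary classes are recorded by the function
$$
   V(y)=y_1+\dots+y_n+\frac{1}{y_1\cdots y_n}\qquad\text{on }\U:=(\C^*)^n.
$$

After a small Hamiltonian perturbation of $L$ we may assume that $L$ is transverse to $T_c$ and that {\em all fibres of $\Phi|_L$ are finite}. Indeed, the fibres of $\Phi$ are locally contained in the members of finitely many finite dimensional families of Lagrangian submanifolds. (Over $\p\Delta$, replace a collapsed circle $z_i=0$ by the real axis.) A non-isolated intersection point of $L$ with a member corresponds to a non-isolated critical point of a generating function. This is a condition of infinite codimension on jets~\cite{AGV}, so Thom's transversality theorem excludes it for generic $L$.
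\medskip

{\bf Disks of minimal area. }
Fix a generic compatible almost complex structure $J_L$. By~\eqref{eq:hyp}, holomorphic disks of area $a$ on $L$ cannot bubble, and they are simple~\cite{La}. So the disks of area $a$ and Maslov index $2$ with one boundary marked point form a closed $n$-manifold.

Lift their boundaries to the universal cover $\tilde L$, and sort the lifts by the element $g\in G:=\pi_1(L)$ which takes the initial point to the end point. For each $g$ we obtain a proper evaluation map from an orientable $n$-manifold to $\tilde L$. Let $n_g$ be its degree, which is defined up to sign. The set $\{g\mid n_g\neq0\}$ is finite and invariant under conjugation. It does not contain $1$, because a disk whose boundary is contractible in $L$ has area in $\pi\Z$. Let $\Lambda\subset G$ be the normal subgroup generated by this set.

\begin{lemma}\label{lem:split}
We have $\Lambda\cong\Z^r$, and $L^\circ:=\tilde L/\Lambda$ is isometric to $T^r\times N$, where $T^r$ is a flat torus and $N$ admits a $1$-Lipschitz diffeomorphism $\varphi:N\to\R^m$, $m=n-r$.
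\end{lemma}

\begin{proof}
An element with finitely many conjugates has bounded displacement function on $\tilde L$. Such an isometry is a translation along the Euclidean factor of $\tilde L$, see~\cite[II.6.15]{BH}. So $\tilde L=\R^r\times N$, where $\Lambda$ is a lattice in $\R^r$ and $N$ is a Hadamard manifold. Let $\varphi$ be the inverse of an exponential map of $N$.
\end{proof}

We orient $L^\circ$ and give it the spin structure which is invariant under the translations of $T^r$. This fixes the signs of the $n_g$. Set
$$
   \T:=\mathrm{Hom}(\Lambda,\C^*),\qquad W(x):=\sum_{g\in\Lambda}n_gx^g,\qquad f(x,y):=V(y)-W(x),
$$
and let $\Gamma\subset\T$ be the compact torus.
\medskip

{\bf Strips with moving boundary. }
Fix a generic path $J_t$ from $J_L$ at $t=0$ to $J_0$ at $t=1$. Choose $0<\eta<a$ smaller than the energy of every nonconstant $J_t$-holomorphic strip between $L$ and $T_c$. We will choose small constants $\eps$, $\delta$ and $q$, in this order. Let $P:=\{\ell_0,\dots,\ell_n\geq\eps\}\subset\Delta$. The letter $C$ denotes constants independent of $\delta$ and $q$.

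Let $p\in P$, and let $\pp:\R\to\Delta$ be a path which is constant near $\pm\infty$, with limits at regular values of $\Phi|_L$. We require
$$
   |\pp-p|\leq C\delta,\qquad \int|\pp'|\leq C\delta,\qquad \int|\pp'|^2\leq C\delta^2.
$$
We consider holomorphic strips $u:\R\times[0,1]\to\CP^n$ of finite energy $E(u)=\int u^*\om$ with
$$
   u(s,0)\in L,\qquad u(s,1)\in T_{\pp(s)}.
$$
The almost complex structures $J_{s,t}$ are $C^\infty$-close to $J_t$ and equal $J_0$ for $t=1$. Define
$$
   \ar_p(u):=E(u)+\int_{t=1}\langle p-\pp,u^*d\theta\rangle,
$$
using the boundary orientation. This is the symplectic area obtained by pushing the boundary onto $T_p$. It is locally constant in families and additive under breaking. The $i$-th disk of index $2$ on any $T_{\pp(s)}$ contributes $\ell_i(p)$ to it.

\begin{lemma}\label{lem:area}
(a) For small $\delta$, every possibly broken strip satisfies
$$
   |\ar_p(u)-E(u)|\leq C\delta\bigl(1+E(u)\bigr),\qquad \ar_p(u)\geq\tfrac12E(u)-\kappa(p),
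$$
where $\kappa(p):=C\delta(|p-c|+\delta)$.

(b) For each $\rho'>0$ there is an $\eps_0>0$, independent of $\eps$, such that for small $\delta$ every strip with $E(u)\leq\eps_0$ satisfies $|\Phi(u(s,0))-p|<\rho'$ for all $s$.
\end{lemma}

\begin{proof}
(a) By compactness of $P$ we may assume that $p$ is near a given point $p_0$. Choose a smooth map $\vartheta:\CP^n\to\R^n$ which equals a branch of $\theta$ near each of the finitely many points of $L\cap T_{p_0}$. After adding constants to the branches, $\vartheta$ vanishes at these points. Let $\chi$ be a cutoff function on $\Delta$ with small support which equals $1$ near $p_0$. Then $\alpha:=\chi(\Phi)(d\theta-d\vartheta)$ vanishes on $L$, and
$$
   \ar_p(u)-E(u)=\int_{t=1}\langle p-\pp,u^*\alpha\rangle+\int_{t=1}\langle p-\pp,d(\vartheta\circ u)\rangle.
$$
By Stokes' theorem and the Cauchy--Schwarz inequality, the first term is at most $C\delta(E+\sqrt E)$ in absolute value. After integration by parts, the second is bounded by $C\delta$ times the values of $|\vartheta|$ at the two ends, plus $\int|\pp'|\,|\vartheta(u(s,1))|\,ds$. This is at most $C\delta$. The first estimate follows, and so does the second if $p$ is bounded away from $c$.

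For $p_0=c$, transversality gives $|\vartheta(z)|\leq C\bigl(\mathrm{dist}(z,L)+|\Phi(z)-c|\bigr)$. The distance from $u(s,1)$ to $L$ is at most the length of $u(s,\cdot)$, whose $L^2$-norm in $s$ is at most $C\sqrt E$. So the second term is at most $C\delta(\sqrt E+|p-c|+\delta)$. Now use $C\delta\sqrt E\leq E/4+C^2\delta^2$.

(b) For each $s$ there is an $s'$ with $|s-s'|\leq1$ such that $u(s',\cdot)$ has length $O(\sqrt E)$. By the mean value inequality along $L$, the distance from $u(s,0)$ to $u(s',0)$ tends to $0$ with $E$. Neither estimate involves the geometry of the $T_{\pp(s)}$.
\end{proof}

{\bf Floer operators. }
Cover $P$ by slightly enlarged open cubes $U_v$ of a grid of mesh $\delta$. The multiplicity of this cover is bounded independently of $\delta$. Each cube is indexed by a regular value $v$ of $\Phi|_L$ near its centre, and we order the indices. We arrange that $c$ is an index and that the ball $B_c$ of radius $\delta/4$ around $c$ meets no cube other than $U_c$. Let $H_v$ be the $\Z/2$-graded Hilbert space spanned by the points of $L^\circ$ over $L\cap T_v$.

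Let $\sigma=(v_0<\dots<v_k)$ be a simplex of the nerve, and put $U_\sigma=\bigcap U_{v_i}$. For $k\geq1$, the gradient lines from the first to the last vertex of a standard simplex give a family of paths $\pp$ from $v_0$ to $v_k$, which we make constant near the vertices. It is compactified to a $(k-1)$-cube, on whose faces the paths break at some $v_i$ or omit some $v_i$. For $k=0$ we take the constant path and divide by translations. We choose generic almost complex structures compatible with the faces, and use $J_t$ for $\sigma=(c)$. A strip is {\em rigid} if it lies in a zero dimensional component of the resulting moduli space.

For $\sigma\neq(c)$, let $\mathcal S_\sigma$ be the set of rigid strips with $\ar_p\leq a-2\kappa(p)$ for some $p\in\overline U_\sigma$. For $\sigma=(c)$ we take the larger set of rigid strips with $E<a+\eta$. Choose lifts of the generators to $\tilde L$ with bounded $\R^r$-coordinates. Then each lift of a strip to $L^\circ$ has a boundary class $[u]\in\Lambda$. For $p\in U_\sigma$ and $x\in\T$ define
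$$
   D_\sigma:=\sum\pm\,q^{\ar_p(u)}x^{[u]}:H_{v_0}\to H_{v_k},
$$
where the sum runs over the lifts of the strips in $\mathcal S_\sigma$. For $\sigma=(c)$ we also record the class $[u]'\in\Z^n$ of the boundary arc on $T_c$, closed up by fixed paths, and set
$$
   D(x,y):=q^{-a/2}\sum\pm\,q^{E(u)}x^{[u]}y^{[u]'},\qquad(x,y)\in\T\times\U.
$$

\begin{lemma}\label{lem:rel}
The sets $\mathcal S_\sigma$ are finite. Put $V_p:=\sum_iq^{\ell_i(p)}$. As $q\to0$, uniformly for $p\in U_\sigma$ and for $x,y$ in compact sets, we have $D_\sigma=O(q^{-\kappa(p)})$ and
\begin{gather}
   D_v^2=V_p+O(q^{a-3\kappa(p)}),\label{eq:r1}\\
   \sum_{0<i<k}\pm D_{\sigma\setminus v_i}+\sum_{i=0}^k\pm D_{v_i\dots v_k}D_{v_0\dots v_i}=O(q^{a-3\kappa(p)})\qquad(k\geq1),\label{eq:r2}\\
   D(x,y)^2=f(x,y)+O(q^\eta).\label{eq:r3}
\end{gather}
For $p\in B_c$ we have $D_c^2=V_p-q^aW(x)+O(q^{a+\eta/2})$.
\end{lemma}

\begin{proof}
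By~\eqref{eq:hyp} and Lemma~\ref{lem:area}(a), a limit configuration containing a sphere or a disk on $L$ has $\ar_p\geq a-\kappa(p)$. So such bubbles do not occur when $\ar_p\leq a-2\kappa(p)$. A disk bubble on a toric fibre lowers the index of the remaining strips by at least $2$. In moduli spaces of dimension at most one it can therefore occur only for $k=0$, as a single disk of index $2$ attached to a constant strip. This proves finiteness for $\sigma\neq(c)$.

Now count the ends of the one dimensional moduli spaces with $\ar_p\leq a-3\kappa(p)$. Both pieces of a broken strip at such an end have $\ar_p\leq a-2\kappa(p)$, so they are counted in the operators. The disk bubbles give the term $V_p$. This proves~\eqref{eq:r1} and~\eqref{eq:r2}.

For $\sigma=(c)$ and $E<a+\eta$, a disk bubble on $L$ must have area $a$ and be attached to a constant strip. Its Maslov index is then the index of the original strips. For generic $J_L$, no such disk of index $1$ passes through $L\cap T_c$, so $\mathcal S_c$ is finite. The disks of index $2$ contribute $n_g$ in each class $g\in G$, and $n_g=0$ for $g\notin\Lambda$. With the usual signs, up to an overall sign which we absorb into the conventions, this gives~\eqref{eq:r3}. The last formula follows from the same count, because by Lemma~\ref{lem:area}(a) the condition $E\geq a+\eta$ implies $\ar_p\geq a+\eta/2$ for small $\delta$.
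\end{proof}

\section{An index formula}\label{sec:index}

{\bf The class $\Theta$. }
We represent $K$-theory classes by families of odd self-adjoint operators with compact resolvent on $\Z/2$-graded Hilbert spaces, which may form a continuous field~\cite[\S17]{Bl}. A family which is invertible over a closed subset defines a relative class. For an odd operator $D$ we will use the inequality
\begin{equation}\label{eq:pos}
   (D+D^*)^2\geq D^2+(D^2)^*.
\end{equation}

Let $D$ be one of our operators on a space spanned by points $z\in L^\circ$. For $\xi\in\R^m$ let $K$ be Clifford multiplication by $\varphi(z)+i\xi\in\C^m$ on $\bigwedge^*\C^m$. Using graded tensor products, put
$$
   \mathcal B(D):=(D+D^*)\otimes1+\nu\,1\otimes K,\qquad\nu>0.
$$
Since $\varphi$ is proper, $\mathcal B(D)$ has compact resolvent. The matrix entries of $D$ only connect points at bounded distance, and $\varphi$ is Lipschitz. So the anticommutator of the two terms is bounded by a constant times $\nu$. Hence $\mathcal B(D)$ is invertible for large $|\xi|$, and also wherever $D+D^*$ is bounded below, provided that $\nu$ is small. We always choose $\nu$ last.

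Let $D'$ be obtained from $D(x,y)$ by multiplying its restriction to the odd part by $\bar f$. Then $D'^2=|f|^2+O(q^\eta)$. Given a compact subset of $\T\times\U$ and a positive lower bound for $|f|$, the family $\mathcal B(D')$ thus defines a relative $K$-class for small $q$. Let $\Theta$ be its Chern character, integrated over $\xi\in\R^m$. We can evaluate $\Theta$ on any given relative cycle in $(\T\times\U,\{f\neq0\})$ once $q$ is small, and two given homologous cycles have the same value for small $q$. On cycles whose boundary lies in $\{\Re f>0\}$ we may replace $D'$ by $D(x,y)$, by interpolating linearly between $\bar f$ and $1$.

The function $V$ is proper and positive on $B:=\R_{>0}^n\subset\U$. So $\Gamma\times B$, cut off where $V$ is large, is such a relative cycle.

\begin{prop}\label{prop:index}
For all small $q$ we have $\langle\Theta,\Gamma\times B\rangle=\pm1$.
\end{prop}

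\begin{proof}
We construct a family over $P\times\Gamma\times\R^m$ and compute its Chern number in two ways.

{\em Step 1: The family. }
For $p\in P$ let $H_p$ be the direct sum, over all simplices $\sigma=(v_0<\dots<v_k)$ with $p\in U_\sigma$, of copies of $H_{v_0}$ shifted in degree by $k$. Choose a partition of unity $\lambda_v$ with supports in the $U_v$, and define
$$
   \DD(\sigma,e):=\sum_{i=1}^k\pm\lambda_{v_i}(\sigma\setminus v_i,e)
   +\sum_{j=0}^k\pm\lambda_{v_0}\cdots\lambda_{v_{j-1}}\bigl((v_j\dots v_k),D_{v_0\dots v_j}e\bigr).
$$
With all $\lambda_v$ replaced by $1$ this is the usual differential of a homotopy colimit, whose signs we use. For positive $\lambda_v$ it is conjugate to that differential by $\prod_{v\in\sigma}\lambda_v$. So each entry of $\DD^2-V_p$ is a monomial in the $\lambda_v$ times an error term from~\eqref{eq:r1} or~\eqref{eq:r2}, and
\begin{equation}\label{eq:DD}
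   \DD^2=V_p+O(q^{a-3\kappa(p)}).
\end{equation}

The operator $\DD$ preserves the set of those vertices of $\sigma$ at which $\lambda_v(p)=0$. So $H_p$ splits accordingly. Call a summand {\em idle} if this set is nonempty. We claim that $\DD+\DD^*$ is bounded below on the idle summands, uniformly in $p$.

To see this, work modulo errors $O(q^{\eps-C\delta})$, so that $\DD^2$ vanishes. Each continuation map $D_{vw}$ has a homotopy inverse, given by the reversed path. By Lemma~\ref{lem:area}(a), this inverse and the homotopies have norm $O(q^{-C\delta})$. Pick $v$ with $\lambda_v(p)\geq1/C$ and filter an idle summand by the number of vertices of $\sigma$ other than $v$. The graded pieces are sums of mapping cones of maps $\pm\lambda_v\,\mathrm{id}$ or $\pm\lambda_vD_{vw}$, so they are contractible. The length of the filtration is bounded. Hence there is an $h=O(q^{-C\delta})$ with $\DD h+h\DD=1+O(q^{\eps-C\delta})$ on the summand. For small $\delta$ this gives
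$$
   \|e\|=O(q^{-C\delta})\bigl(\|\DD e\|+\|\DD^*e\|\bigr).
$$
On the other hand, $\|(\DD+\DD^*)e\|^2=\|\DD e\|^2+\|\DD^*e\|^2+O(q^\eps)\|e\|^2$. The claim follows.

Choose continuous functions $0\leq\rho_v\leq1$ which are positive exactly on $U_v$ and equal $1$ on the support of $\lambda_v$. Multiply $\mathcal B(\DD)$ by $\prod_{v\in\sigma}\rho_v^{-1}$ on the part belonging to $\sigma$. This factor is constant on each of the above summands. By the claim, the spectrum of a summand goes to infinity as the summand leaves $H_p$. So we obtain a family with compact resolvent on the continuous field $(H_p)$. The same rescaling is understood in all deformations below.

{\em Step 2: Localization at $c$. }
There is a constant $c_0>0$ with $\min_i\ell_i(p)\leq a-c_0|p-c|$. For $p\notin B_c$ and small $\delta$ we have $3\kappa(p)\leq c_0|p-c|/2$. So $V_p$ dominates the error in~\eqref{eq:DD}, and by~\eqref{eq:pos} the family is invertible outside $B_c$. In particular, it defines a compactly supported class over the interior of $P\times\Gamma\times\R^m$. Let $I$ be its Chern number.

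Over $B_c$ we have $\DD=D_c$. Put $y_i=q^{\ell_i(p)-a}$, so that $V_p=q^aV(y)$. By the last formula in Lemma~\ref{lem:rel}, the family is invertible outside the set $\{V(y)\leq\max_\Gamma|W|+1\}$. This is a compact subset of $B$ which does not depend on $q$. On it, $q^{-a/2}D_c$ is conjugate to $D(x,y)$ by a positive diagonal matrix bounded together with its inverse. Excision gives $I=\pm\langle\Theta,\Gamma\times B\rangle$.

{\em Step 3: Passing to low energy. }
The following choices are made before $\eps$. Pick a ball $O\subset L$ on which $\Phi$ is a diffeomorphism onto an open subset with closure in the interior of $\Delta$. Let $\rho$ be much smaller than the radius of $O$ and the convexity radius of $L$. Since $\Phi|_L$ has finite fibres, there is a finite open cover $\{\Delta_\alpha\}$ of $\Delta$ such that all components of the sets $L\cap\Phi^{-1}(\Delta_\alpha)$ have diameter less than $\rho$. Choose a point in each component and a partition of unity $\chi_\alpha$. Choose $\rho'$ so that the $\rho'$-neighbourhood of the support of $\chi_\alpha$ lies in $\Delta_\alpha$.

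For $z\in L$ with $|\Phi(z)-p|<\rho'$, consider the chosen points in the components containing $z$. Let $\psi(p,z)\in L$ be their centre of mass with weights $\chi_\alpha(p)$. The map $\psi$ is continuous, moves $z$ by less than $\rho$, and is {\em locally constant in $z$}. We lift it to $L^\circ$.

Let $\eps_0$ be given by Lemma~\ref{lem:area}(b). Take $\eps<\eps_0/4$ so small that $\Phi(O)$ lies in the interior of $P$. Let $\DD_{\rm low}$ be defined like $\DD$, using only strips with $E\leq\eps_0$. Then $\DD-\DD_{\rm low}=O(q^{\eps_0/3})$ for small $\delta$, whereas $V_p\geq q^\eps$ on $\p P$. So along the linear homotopy from $\DD$ to $\DD_{\rm low}$, the family stays invertible over $\p P$ and on the idle summands. We may also replace $\varphi(z)$ by $\varphi(\psi(p,z))$ in $K$, since this is a bounded change. Neither step changes $I$.

{\em Step 4: The low energy index. }
By Lemma~\ref{lem:area}(b), $\DD_{\rm low}$ only connects generators with the same value of $\psi$. So $H_p$ splits into finite dimensional blocks indexed by these values. Let $Q$ be a compactly supported $K$-class on $L^\circ\times\Gamma\times\R^m$, represented by a graded bundle with an odd self-adjoint endomorphism $K_Q$. Taking $\DD_{\rm low}$ at $x=1$, we can form the family
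$$
   (\DD_{\rm low}+\DD_{\rm low}^*)\otimes1+1\otimes\psi^*K_Q.
$$
Its two terms anticommute. Its Chern number $I(Q)$ depends only on the class $Q$ and is additive in $Q$.

The boundary on $L^\circ$ of a low energy strip stays in a small ball around the value of $\psi$. Hence the weights $x^{[u]}$ amount to twisting by the pullback under $\psi$ of the Poincar\'e line bundle on $T^r\times\Gamma$. Thus $I=I(Q_0)$, where $Q_0$ is the product of this line bundle with the Bott class of $N\times\R^m\cong\C^m$.

In $K$-theory the Poincar\'e bundle equals $\prod_{j=1}^r(1+\beta_j)$, where $\beta_j$ is pulled back from a Bott class on the $j$-th factor $S^1\times S^1$. A monomial which omits some $\beta_j$ gives a family independent of one circle factor of $\Gamma$, so it contributes zero. What remains of $Q_0$ is the Bott class of a small ball in the $2n$-manifold $L^\circ\times\Gamma\times\R^m$. We move this ball so that its projection to $L^\circ$ lies near the centre of a lift of $O$.

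For each $p$, at most one block now matters. It contains one generator for each simplex $\sigma$ with $p\in U_\sigma$, namely the point of the lift of $O$ over $v_0$. These points all have the same parity, so the block has Euler characteristic $\pm\sum_\sigma(-1)^{\dim\sigma}=\pm1$. The value of $\psi$ on this block is a map of $p$ which is close to $(\Phi|_O)^{-1}$, so it has degree $\pm1$ over the centre of $O$. Our class is therefore a virtual bundle of rank $\pm1$ times the pullback of the Bott class under a map of degree $\pm1$. Hence $I=\pm1$.
\end{proof}

\section{Level sets of Laurent polynomials}\label{sec:hodge}

In this section $W$ is an arbitrary nonconstant Laurent polynomial on an algebraic torus $\T$ with compact torus $\Gamma$. We write $Y_s=\{W=s\}$ and $Z_s=\{V=s\}$, and denote smooth projective compactifications by $\bar Y_s$ and $\bar Z_s$. The parameter $s$ ranges over a Zariski open set $S\subset\C$ over which these families are smooth and locally trivial. We identify cycles on compactifications with their Poincar\'e duals. Let $\Omega$ be the standard logarithmic volume form on $\T$, and let $\varpi_W$ be the form on $Y_s$ defined by $\varpi_W\wedge dW=\Omega$.
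\medskip

{\bf Vanishing tori. }
Choose a vertex $v\neq0$ of the Newton polytope of $W$ and a real vector $w$ such that $x^v$ is unbounded and dominates the other monomials of $W$ on $e^{\lambda w}\Gamma$ as $\lambda\to\infty$. For large $R$, the set
$$
   \Gamma_R:=\Bigl\{x\in\bigcup_{\lambda>0}e^{\lambda w}\Gamma\;\Bigm|\;|W(x)|=R\Bigr\}
$$
is a torus isotopic to $\Gamma$. It fibres over the circle $|s|=R$ with fibres $\gamma\subset Y_s$. In particular, $\gamma$ is invariant under the monodromy at infinity. For $W=V$ we denote this cycle by $\gamma_V$.
\medskip

{\bf The mirror family of $\CP^n$. }
For $s>n+1$ the sphere $b:=Z_s\cap B$ is the vanishing cycle of the critical value $n+1$ of $V$. Let $\HH$ be the kernel of $H_{n-1}(Z_s;\Q)\to H_{n-1}(\U;\Q)$. We recall the following classical facts, see~\cite{Ba,Ka2}.

(F1) $\HH$ is an absolutely irreducible local system of rank $n$ which contains $b$. Its monodromy at infinity is unipotent with a single Jordan block.

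(F2) $H^{n-1,0}(\bar Z_s)=\C\,\varpi_V$, and $\HH$ embeds into $H^{n-1}(\bar Z_s;\Q)$ as a variation of Hodge structure whose complexification contains $\varpi_V$.

(F3) The periods of $\varpi_V$ over $\HH$ solve a hypergeometric equation. They are $O(|s|^{-1}\log^{n-1}|s|)$ at infinity and at most logarithmic at the critical values.

Since $B$ meets the compact torus of $\U$ transversely in one point, and since moving $w$ displaces $\gamma_V$ from itself, we also have
\begin{equation}\label{eq:gb}
   \gamma_V\cdot b=\pm1,\qquad\gamma_V\cdot\gamma_V=0.
\end{equation}

{\bf Morphisms from the mirror family. }
For the rest of this section, let $\dim\T=n$ and let $F:\HH\to H^{n-1}(\bar Y_s;\Q)$ be a nonzero morphism of variations of Hodge structure. By (F1), $F$ is injective and there is a rational number $d(F)$ with
$$
   F\alpha\cdot F\beta=d(F)\,\alpha\cdot\beta\qquad\text{for all }\alpha,\beta\in\HH.
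$$
Taking $\alpha=\varpi_V$ and $\beta=\bar\varpi_V$ shows that $d(F)\neq0$.

\begin{lemma}\label{lem:log}
The form $F(\varpi_V)$ is a nonzero constant multiple of $\varpi_W$, and $0$ is an interior point of the Newton polytope of $W$.
\end{lemma}

\begin{proof}
Write $F(\varpi_V)\wedge dW=g\,\Omega$ with a holomorphic function $g$ on $W^{-1}(S)$. Fubini's theorem and (F3) give
$$
   \int_{|W|\leq R}|g|^2|\Omega|^2=|d(F)|\int_{|V|\leq R}|\varpi_V\wedge dV|^2=O(\log^{2n}R).
$$
So $g$ is locally square integrable and extends holomorphically to $\T$. For some $\epsilon>0$, the set $\{|W|\leq R\}$ contains the Reinhardt domain on which $\bigl|\log|x_i|\bigr|\leq\epsilon\log R$ for all $i$. There the monomials are orthogonal, and the norm of each nonconstant one grows like a positive power of $R$. Hence $g$ is constant, and $\{|W|\leq R\}$ has finite volume. If $0$ were not an interior point, then $W$ would be bounded on a tube around some $\bigcup_{\lambda>0}e^{\lambda w}\Gamma$, and such a tube has infinite volume.
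\end{proof}

Once $0$ is known to be an interior point, we choose the compactifications as follows. Take a smooth projective toric variety $X\supset\T$ whose fan refines the normal fan of the Newton polytope. Near each fixed point of $X$, the function $1/W$ is a unit times a monomial involving all $n$ coordinates. Blow up $X$, away from $\T$ and from the fixed points, so that $W$ becomes a morphism to $\CP^1$ whose fibre over $\infty$ has normal crossings. Let $\bar Y_s$ be its fibres, and do the same for $V$.

We will use the following description of the monodromy~\cite{Cl,St}. Let $\mathcal N$ be the logarithm of a unipotent power of the monodromy at infinity on $H^{n-1}(\bar Y_s)$. Let $\gamma_j$ be the connected tori which vanish at the $n$-fold points of the fibre over $\infty$. They span the weight zero part of the limit mixed Hodge structure, and
\begin{equation}\label{eq:PL}
   \mathcal N^{n-1}\alpha=\pm\sum_je_j\,(\alpha\cdot\gamma_j)\,\gamma_j,
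\end{equation}
where $e_j>0$ depends only on the corresponding point. (For a reduced fibre one can take $e_j=1$, and the general case follows by semistable reduction.)

\begin{lemma}\label{lem:gamma}
For this compactification, $\gamma\in F(\HH)$.
\end{lemma}

\begin{proof}
Write $\gamma^v$ for the cycle associated to the vertex $v$. We first show that its class in $\bar Y_s$ does not depend on $v$. A holomorphic $(n-1)$-form on $\bar Y_s$ defines a section of the dualizing sheaf of the closure of $Y_s$ in $X$. Since $H^1(X,K_X)=0$, it is the residue of $g\,\Omega/(W-s)$ for a Laurent polynomial $g$ with exponents in the interior of the Newton polytope. Up to a universal factor, its integral over $\gamma^v$ is the difference of the integrals of $g\,\Omega/(W-s)$ over $\Gamma$ and over $e^{\lambda w}\Gamma$ with $\lambda\gg0$. The second integral vanishes, because the expansion of $g/(W-s)$ at the vertex $v$ has no constant term.

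So $\gamma^v-\gamma^{v'}$ pairs trivially with all holomorphic forms, for all large $s$. It has weight zero, so it is killed by $\mathcal N$ and also pairs trivially with the top step of the limit Hodge filtration. The weight zero part is dual to the graded piece of weight $2n-2$, which has type $(n-1,n-1)$. Hence $\gamma^v=\gamma^{v'}$.

By Lemma~\ref{lem:log} we have $s\varpi_W\in F(\HH)\otimes\C$. We apply~\eqref{eq:PL} to this class and let $s\to\infty$. Every toric stratum of $X$ has a fixed point in its closure, so $\Omega$ has no poles along the exceptional divisors. Thus at an $n$-fold point which is not a fixed point, $\Omega$ is regular along at least one branch, and $\int_{\gamma_j}s\varpi_W\to0$. At a fixed point the tori $\gamma_j$ are the components of some $\gamma^v$. There the integrals converge to a universal nonzero constant divided by the number of components. Since $F(\HH)\otimes\C$ is closed and invariant under $\mathcal N$, it contains a positive linear combination of the $\gamma^v$. This is a positive multiple of $\gamma$.
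\end{proof}

\begin{prop}\label{prop:inverse}
If $\gamma\cdot F(b)=\pm1$, then $1/d(F)$ is an integer.
\end{prop}

\begin{proof}
Write $d=d(F)$. Lemma~\ref{lem:gamma}, applied to $V$ and the inclusion, shows that $\gamma_V\in\HH$. By (F1), the invariants of the monodromy at infinity in $F(\HH)$ form a line. Hence $\gamma=\lambda F(\gamma_V)$ for some $\lambda\in\Q$. The hypothesis and~\eqref{eq:gb} give $\lambda d=\pm1$.

Let $\mathsf M$ be the monodromy along a loop in $S$ around $n+1$. The Picard--Lefschetz formula and~\eqref{eq:gb} give $\mathsf M\gamma_V=\gamma_V\pm b$. Therefore
$$
   \gamma\cdot\mathsf M\gamma=\lambda^2d\;\gamma_V\cdot(\gamma_V\pm b)=\pm1/d.
$$
The left hand side is an intersection number of integral cycles.
\end{proof}

{\bf An integrality lemma. }
Fix $s\in S$, and let $Y'$ be a smooth projective variety of pure dimension $n-1$. A coherent sheaf $M$ on $Y'\times\bar Z_s$ defines a morphism of Hodge structures
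$$
   F_M:H^{n-1}(\bar Z_s)\to H^{n-1}(Y'),
$$
the K\"unneth component of $\ch_{n-1}(M)$. By (F2) there is a number $d_M$ with
$$
   F_M\varpi_V\cdot F_M\bar\varpi_V=d_M\,\varpi_V\cdot\bar\varpi_V.
$$
Cycles supported over a divisor in either factor annihilate holomorphic $(n-1)$-forms. So the form $F_M\varpi_V$ depends only on the restriction of $M$ to a product of dense Zariski open sets. It is compatible with pullback and pushforward under \'etale covers of the first of these sets.

\begin{lemma}\label{lem:int}
Let a finite group $G'$ act on $Y'$ so that the fixed set of each $h\neq1$ has dimension less than $n-1$. Suppose that a finite central extension of $G'$ acts on $M$, covering the action on the first factor, with kernel acting by scalars. Then $d_M/|G'|$ is an algebraic integer.
\end{lemma}

\begin{proof}
Let $M_1,M_2$ be the two pullbacks of $M$ to $Y'\times\bar Z_s\times\bar Z_s$. The derived tensor product $M_1^\vee\otimes M_2$ is $G'$-equivariant. Let $\mathcal K$ be the $G'$-invariant part of its derived pushforward to $\bar Z_s\times\bar Z_s$. As a correspondence, $\mathcal K$ acts on the topological $K$-theory of $\bar Z_s$. So its action on $H^*(\bar Z_s;\C)$ preserves a lattice. It also preserves the difference $i-j$ of the Hodge bidegree $(i,j)$. By (F2), $\varpi_V$ is an eigenvector, and its eigenvalue is an algebraic integer.

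By the Lefschetz--Riemann--Roch theorem~\cite{BFQ}, $\ch(\mathcal K)$ is the average over $h\in G'$ of the integrals over the fixed sets $Y'^h$ of
$$
   \ch_h(M_1^\vee)\,\ch_h(M_2)\,\tau_h.
$$
Here $\ch_h$ is the equivariant Chern character at a lift of $h$, and $\tau_h$ is a sum of classes of type $(j,j)$ on $Y'^h$, with $\tau_1$ the Todd class. The term for $h$ therefore acts by a map which factors through $H^*(Y'^h)$ and preserves $i-j$. For $h\neq1$ this cohomology has no classes with $i-j=n-1$, so the term kills $\varpi_V$. The term for $h=1$ acts on $\varpi_V$ as $\pm F_M^tF_M=\pm d_M$. So the eigenvalue is $\pm d_M/|G'|$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

We return to the notation of Section~\ref{sec:strips}. Both theorems follow from the next two propositions.

\begin{prop}\label{prop:flat}
If $L$ has nonpositive curvature and $\Amin(L)\geq a$, then $r=n$, and $L$ is flat, monotone and orientable.
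\end{prop}

\begin{proof}
If $r=0$, then $W=0$ and $f>0$ on $\Gamma\times B$. This contradicts Proposition~\ref{prop:index}. So $r\geq1$ and $W$ is nonconstant.

Let $\alpha$ be an $(r-1)$-cycle in $Y_s$ and $\beta$ an $(n-1)$-cycle in $Z_s$. Transporting $\beta$ over a small disk around $s$ and taking the product with $\alpha$ gives a relative cycle in $(\T\times\U,\{f\neq0\})$. Let $\langle\alpha,\beta\rangle$ be the value of $\Theta$ on it. Transporting $\alpha$ and $\beta$ together along a loop in $S$ gives a homologous relative cycle. The homology groups of the fibres and the group $\pi_1(S)$ are finitely generated, so only finitely many chains are involved. For small $q$ we thus obtain a monodromy invariant pairing
$$
   H_{r-1}(Y_s;\Q)\otimes H_{n-1}(Z_s;\Q)\to\Q.
$$

The relative cycle $\Gamma\times B$ is homologous to $\Gamma_R\times B$. The latter meets $\{f=0\}$ transversely along $\gamma\times b\subset Y_R\times Z_R$. So Proposition~\ref{prop:index} says that
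\begin{equation}\label{eq:one}
   \langle\gamma,b\rangle=\pm1.
\end{equation}
By (F1), the pairing embeds $\HH$ into the local system $H^{r-1}(Y_s;\Q)$. By the monodromy theorem for smooth, not necessarily compact varieties~\cite{Ka1}, the Jordan blocks of the local monodromies on $H^{r-1}$ have size at most $r$. The monodromy of $\HH$ at infinity has a block of size $n$. Hence $r=n$.

By Lemma~\ref{lem:split}, $L$ is flat and $\Lambda$ has finite index in $G$. Let $\mu$ be the Maslov class. The homomorphism $\om-\frac a2\mu$ on $\pi_2(\CP^n,L)$ vanishes on a line, so it descends to $G$. It vanishes on the generators of $\Lambda$, hence on $G$. So $L$ is monotone. Since $W\neq0$, there are disks of area $a$, and by~\eqref{eq:hyp} all areas lie in $a\Z$. Thus $\mu$ is even and $L$ is orientable.
\end{proof}

\begin{prop}\label{prop:torus}
Under the same assumptions, $\Lambda=G$. In particular, $L$ is a torus.
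\end{prop}

\begin{proof}
{\em Step 1: The correspondence. }
The Lagrangians $L$ and $T_c$ are now monotone with minimal Maslov number $2$, and $m=0$. So there are only finitely many rigid strips between them. Counting all of them with weights $x^{[u]}y^{[u]'}$ gives an odd endomorphism $D_\infty$ of a free module $\mathcal E$ of finite rank over $\C[\T\times\U]$, and $D_\infty^2=f$, see~\cite{Oh,CHL}.

By monotonicity, the energy of a rigid strip equals $a/2$ plus the difference of the values of a fixed function at its two ends. So $D(x,y)$ is obtained from $D_\infty$ by conjugating with a positive diagonal matrix and dropping terms of size $O(q^{a/2+\eta})$. Since $D(x,y)=O(q^{-a/2})$, relation~\eqref{eq:r3} persists while we drop these terms. Hence $\Theta$ is the Chern character of the relative class defined by $D_\infty:\mathcal E_{\rm even}\to\mathcal E_{\rm odd}$.

Let $M$ be the cokernel of this map, a coherent sheaf on $\{f=0\}$. Over $S$ the hypersurface $\{f=0\}$ is smooth with trivial normal bundle, $M$ is locally free on it, and the relative class is $M$ times the Thom class. Therefore
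$$
   \langle\alpha,\beta\rangle=\pm\langle\ch_{n-1}(M),\alpha\times\beta\rangle.
$$
Extend $M$ to a coherent sheaf on the fibre product of the compactified families over $S$. We obtain a morphism of variations of Hodge structure $F:=F_M|_\HH$, and $\gamma\cdot F(b)=\pm1$ by~\eqref{eq:one}. This holds for every choice of compactifications. By Lemma~\ref{lem:log} we may use those of Lemma~\ref{lem:gamma}. Proposition~\ref{prop:inverse} then shows that $d:=d(F)=d_M$ satisfies
\begin{equation}\label{eq:small}
   0<|d|\leq1.
\end{equation}

{\em Step 2: A deck transformation. }
Suppose that $\Lambda\neq G$. Pick $h\in G$ whose image in $G/\Lambda$ has prime order $k$, and put $z:=h^k\in\Lambda$. The element $z$ is not a $k$-th power in $\Lambda$. Indeed, a $k$-th root $z'\in\Lambda$ would be unique, so it would commute with $h$, and $hz'^{-1}$ would be a nontrivial torsion element of $G$.

The element $h$ acts on $L^\circ=T^n$ by an orientation preserving affine map, so it lifts to the invariant spin structure. Thus it induces an even automorphism $\tau$ of $\mathcal E$ which commutes with $D_\infty$. This automorphism is linear in $y$ and covers the action of $h$ on $\T$ by conjugation. It satisfies $\tau^k=\pm x^z$, with the sign depending on the lift. In particular, $h$ preserves $W$, and $\tau$ acts on $M$. With the same sign, set
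$$
   \T':=\{(x,\zeta)\mid\zeta^k=\pm x^z\}.
$$
This is an algebraic torus, and the projection $\mathrm{pr}:\T'\to\T$ is \'etale of degree $k$. Let $W'=W\circ\mathrm{pr}$, with level sets $Y'_s$. We show that $d/k$ is an algebraic integer. Since $d$ is rational, this contradicts~\eqref{eq:small}.

{\em Case 1: $h$ acts nontrivially on $\Lambda$. }
Lift $h$ to $\T'$ so that it fixes $\zeta$. Together with the deck group of $\mathrm{pr}$ it generates a faithful action of $G'=(\Z/k)^2$ on $\T'$ which preserves $W'$. For generic $s$, no nontrivial element fixes a component of $Y'_s$ pointwise. On $M':=\mathrm{pr}^*M$, the automorphism $\zeta^{-1}\tau$ has order $k$, and it commutes with the deck transformations up to $k$-th roots of unity. So a finite central extension of $G'$ acts on $M'$.

Choose an equivariant smooth compactification of $Y'_s$ and an equivariant coherent extension of $M'$. Since $F_{M'}\varpi_V=\mathrm{pr}^*F\varpi_V$, we have $d_{M'}=kd$. By Lemma~\ref{lem:int}, $kd/k^2=d/k$ is an algebraic integer.

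{\em Case 2: $h$ acts trivially on $\Lambda$. }
Now $\tau$ is linear over $\C[\T\times\U]$. Letting $\zeta$ act by $\tau$, we see that $M=\mathrm{pr}_*M'$ for a coherent sheaf $M'$ on $\{W'=V\}\subset\T'\times\U$. Hence $F\varpi_V=\mathrm{pr}_*F_{M'}\varpi_V$, and so $F_{M'}|_\HH\neq0$. By Lemma~\ref{lem:log} for $W'$, the form $F_{M'}\varpi_V$ is a multiple of $\mathrm{pr}^*\varpi_W$. Pushing forward such a form multiplies its squared norm by $k$, so $d=k\,d_{M'}$. By Lemma~\ref{lem:int} with the trivial group, $d_{M'}=d/k$ is an algebraic integer.

Both cases are impossible, so $G=\Lambda$ and $L=L^\circ=T^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $L$ is not a monotone torus, then $\Amin(L)<a$ by Propositions~\ref{prop:flat} and~\ref{prop:torus}. The areas of disks on $L$ form a subgroup of $\R$ containing $\pi$. So this group is either dense or equal to $\frac{\pi}{j}\Z$ with $j\geq n+2$. In both cases it has an element in $(0,\pi/(n+2)]$.

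Conversely, on a monotone torus we have $\om=\frac a2\mu$ with $\mu$ even, so $\Amin\geq a$. Equality holds because $W\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mon}]
We have $\om=\frac a2\mu$. If there is no disk of Maslov index $1$, then $\Amin(L)\geq a$, and $L$ is a torus by Proposition~\ref{prop:torus}. This proves (a). Part (b) is the equality $\Lambda=G$.
\end{proof}

\appendix

\section{Examples which are not flat}\label{app:sharp}

\begin{prop}
Let $\Sigma$ be the closed orientable surface of genus $5$. For each $n\geq3$ there is a Lagrangian $L_n\cong\Sigma\times T^{n-2}$ in $\CP^n$ with $\Amin(L_n)=\pi/(n+2)$.
\end{prop}

\begin{proof}
Let $X\subset\CP^3$ be the quartic with affine equation $\sum_{i=1}^3(x_i^2-1)^2=3/2$. It is smooth, since the critical values of the left hand side are $0,1,2,3$ and its leading part is the Fermat polynomial. Its real locus bounds a regular neighbourhood of the edges of a cube in $\R^3$, so it is a Lagrangian copy of $\Sigma$ in $X$. Every loop in $\Sigma$ is contractible in $\mathbb{RP}^3$. Hence all disks with boundary on $\Sigma$ have area in $\pi\Z$.

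By Biran's decomposition theorem~\cite{Bi}, the open unit disk bundle in the normal bundle of $X$ embeds symplectically into $\CP^3$ when equipped with the form
$$
   \mathrm{pr}^*\om+\frac\pi4\,d(\varrho^2\alpha).
$$
Here $\varrho$ is the fibre radius, and $\alpha$ is a connection form with integral $1$ over the fibre circle and $d\alpha=-\frac4\pi\mathrm{pr}^*\om$. Let $L_3$ be the circle bundle $\{\varrho^2=4/5\}$ over $\Sigma$. It is Lagrangian. The bundle is flat over $\Sigma$, so $L_3\cong\Sigma\times S^1$.

The fibre disks have area $\pi/5$. Since $X$ is simply connected, each loop in $\Sigma$ bounds a disk in $X$. A lift of this disk to $\{\varrho^2=4/5\}$ has one fifth of its area. The boundaries of these lifts and the fibre generate $\pi_1(L_3)$. So the group of areas of $L_3$ is $\frac\pi5\Z$.

Now rescale so that a line has area $5$, and let $\hat L\subset\C^4$ be the preimage of $L_3$ under the Hopf fibration. Its group of areas is $\Z$. It is a flat circle bundle over $\Sigma\times S^1$, whose cohomology has no torsion, so $\hat L\cong\Sigma\times T^2$. For $n\geq4$, the product of $\hat L$ with $n-3$ round circles of area $1$ lies on the sphere $\{\pi|z|^2=n+2\}\subset\C^{n+1}$ and is invariant under the Hopf action. Its quotient $L_n\cong\hat L\times T^{n-4}$ is Lagrangian in $\CP^n$, where lines now have area $n+2$, and its group of areas is $\Z$. Rescaling back gives the claim.
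\end{proof}

\end{document}
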